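# Macroscopic bounds imply the exponential H-theorem for the Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boltzmann equation for cutoff hard potentials, on the torus or in any bounded C² domain with specular reflection. We prove that every finite-energy, finite-entropy solution with bounded collision frequency converges to equilibrium exponentially fast in relative entropy. No smallness, regularity or pointwise bound on the distribution function is assumed. For hard spheres on the torus, with polynomially decaying data, a bound on the mass density alone excludes blow-up and gives exponential convergence in the uniform norm.

## 1. Introduction

### 1.1 Setting

Let $\Omega$ be $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, or a bounded connected open set of $\mathbb R^3$ with $C^2$ boundary and specular reflection. We study
$$\mathcal Tf:=\partial_tf+v\cdot\nabla_xf=Q(f,f)=\int\mathcal B\,(f'f'_*-ff_*)\,dv_*d\sigma=Q^+(f,f)-f\,Lf .$$
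Here $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$, and
$$\mathcal B=|v-v_*|^\gamma\beta(\cos\vartheta),\qquad 0<\gamma\le1,\qquad 0<\inf\beta\le\sup\beta<\infty,$$
where $\vartheta$ is the angle between $v-v_*$ and $\sigma$. We may take $\beta$ even, so that the bilinear operator $Q^+$ is symmetric. *Hard spheres* means $\gamma=1$ and $\beta=1/4\pi$. Write $\langle v\rangle=(1+|v|^2)^{1/2}$, $\Delta\varphi=\varphi'+\varphi'_*-\varphi-\varphi_*$, and
$$d(f)=\frac14\int\mathcal B\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,dv\,dv_*d\sigma,\qquad D(t)=\int_\Omega d(f)\,dx .$$

The free flow $\Phi_t$, with reflections, is defined almost everywhere and preserves $|v|$ and Lebesgue measure [8]. An identity $\mathcal T\Psi=S$ means that $\Psi$ is locally absolutely continuous along almost every trajectory, with derivative $S$. This includes the boundary condition. When both functions are integrable, it gives $\frac d{dt}\iint\Psi=\iint S$.

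A **solution** on $[0,T)$ is a function $f\ge0$ such that:

- the gain and loss terms are locally integrable along almost every trajectory, and $\mathcal Tf=Q(f,f)$;
- the mass $\iint f$ is a positive constant, and $\iint f(t)|v|^2\le\iint f_0|v|^2<\infty$;
- $\iint f(t)\log f(t)+\int_0^tD\le\iint f_0\log f_0<\infty$.

These are the standard properties of DiPerna–Lions solutions [10].

Let $\mathcal I$ be the space of functions $a+b(x)\cdot v+c|v|^2$, where $a,c$ are constants and $b$ is a rigid velocity field tangent to $\partial\Omega$. On the torus, $b$ is any constant vector. These functions are constant along the flow. The **equilibrium** of $f$ is the Maxwellian $M$ with $\log M\in\mathcal I$ and $\iint(f_0-M)\psi=0$ for all $\psi\in\mathcal I$. It may rotate if $\Omega$ is axisymmetric. Put
$$\mathcal H(t)=\iint\Big(f\log\frac fM-f+M\Big)dx\,dv .$$

### 1.2 Previous results

Maxwellian lower bounds were proved by Pulvirenti and Wennberg [23] for homogeneous solutions, by Mouhot [20] on the torus, by Briant [5] in convex domains, and by Su [24] in nonconvex domains. The last two works assume continuity.

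A main purpose of such bounds is the theorem of Desvillettes and Villani [9]. It gives $\mathcal H(t)=O(t^{-\infty})$ if $f$ has such a lower bound and all its moments and Sobolev norms are bounded uniformly in time. Gualdani, Mischler and Mouhot [12] made the rate exponential for hard spheres on the torus, again assuming smoothness. But the cutoff equation does not regularize, and boundaries create singularities [1].

The strongest large-data results I know without smoothness are both on the torus.

- He, Jiang, Kim, Lee and Park [14] prove exponential convergence, with a nonconstructive prefactor, for weighted $L^\infty$ data. They assume $\sup_t\int W(v)\sup_xf\,dv<\infty$ for suitable weights $W$.
- Lee [16] proves constructive convergence assuming $ce^{-C|v|^2}\le f\le C\langle v\rangle^{-m}$ for all time. The rate is exponential for large $m$. He also obtains a criterion involving only the density, but for the BGK model.

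Both hypotheses bound $f$ itself uniformly in $x$. With specular reflection, large amplitudes are treated in [11] for uniformly convex domains and small relative entropy. Purely macroscopic hypotheses suffice for the non-cutoff equation on the torus, through the regularity theory of Imbert and Silvestre [15], which has no cutoff analogue.

### 1.3 New results

**Theorem 1.** *Let $f$ be a solution on $[0,\infty)$ such that*
$$\int\langle v\rangle^\gamma f(t,x,v)\,dv\le A\quad\text{for a.e. }(t,x).\tag{A}$$
*Then:*

1. *for every $\tau>0$, $f\ge c_\tau e^{-C_\tau|v|^2}$ almost everywhere for $t\ge\tau$;*
2. *$\mathcal H(t)\le Ce^{-\lambda t}\,\mathcal H(0)$ for all $t\ge0$.*

*The positive constants depend only on $\Omega,\mathcal B,A,M$ and an upper bound for $\mathcal H(0)$, and in (1) on $\tau$.*

Condition (A) says that $Lf\le C\langle v\rangle^\gamma$. It is weaker than bounded local mass and energy, and weaker than the hypotheses of [9, 12, 14, 16].

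The proof also gives $\mathcal H(t)\le2\int_t^{t+T_0}D$ for $t\ge1$ and a fixed $T_0$. So Cercignani's linear entropy inequality, which fails as a static inequality [4], holds along these solutions after integration in time.

**Theorem 2 (the density is the only obstruction).** *Consider hard spheres on $\mathbb T^3$, and let $k>6$. Let $f$ be a solution on $[0,T)$, $T\le\infty$, such that*
$$N(t):=\sup_{s\le t}\|\langle v\rangle^kf(s)\|_{L^\infty_{x,v}}$$
*is finite for each $t<T$. Suppose only that $\int f\,dv\le A$ almost everywhere. Then $\sup_{t<T}N(t)\le C$, where $C$ depends only on $k$, $A$, $N(0)$ and the mass.*

*If $T=\infty$, then Theorem 1 applies, and $\|\langle v\rangle^{k'}(f(t)-M)\|_{L^\infty}$ decays exponentially for every $k'<k$.*

Thus the temperature cannot blow up, in finite or infinite time, unless the density does. One ingredient is an unconditional form of the filling of the vacuum.

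**Theorem 3.** *Let $f$ be any solution on $[0,T)$. For $\tau\in(0,1]$ and $R,\delta>0$ there is $c>0$ such that, for every $t\in[2\tau,T)$, we have $f\ge c$ on $[t-\tau,t]\times\Omega\times B_R$ outside a set of measure at most $\delta$. The constant depends on $f$ only through its mass and upper bounds for its initial energy and entropy.*

Theorems 1 and 2 are conditional: I do not prove that the macroscopic bounds hold for all data. Theorem 2 is proved only on the torus.

### 1.4 Method and credit

Given a Maxwellian lower bound, $d(f)$ dominates the *linearized* Dirichlet form of $\log f$. The rigidity of local Maxwellians then becomes a linear problem (§§5–6). Large velocities are controlled by a linear moment inequality for the Hellinger density (§4). For Theorem 2, a flux estimate shows that fast particles can lower the collision frequency only by an arbitrarily small power of $N$, while dispersion gains a fixed power (§8).

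Several ideas come from earlier work.

- A transport estimate is applied to $\log f$ on the torus in [16].
- Section 6 uses Guo's macroscopic equations [13], and a space-time Nečas–Lions inequality as in [6].
- Spreading is due to Carleman [7] and [23], and smoothing by $Q^+$ to Lions [17].
- The moment arguments adapt [3, 19].
- The polynomial barrier goes back to [7], and the multiplier in §8 is of Lions–Perthame type [18].

Below, $c$ and $C$ denote positive constants with the dependence allowed in the statement being proved.

## 2. The gain term

Let $\Gamma$ be the hard-sphere gain operator. Carleman's representation reads
$$\Gamma(g,h)(v)=\frac1\pi\iint g(p)h(p_*)\,\delta\big((p-v)\cdot(p_*-v)\big)\,dp\,dp_*=\frac1\pi\int\frac{g(p)}{|p-v|}\Big(\int_{v+(p-v)^\perp}h\Big)dp .$$
On the support of the integral, $|p|^2+|p_*|^2\ge|v|^2$. For a general kernel and $g\ge0$ supported in $B_R$,
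$$Q^+(g,g)\ge cR^{\gamma-1}\Gamma(g,g).\tag{2.1}$$

**Lemma 4.**

(a) $\|\Gamma(g,h)\|_\infty\le C\|g\|_\infty^{1/3}\|g\|_1^{2/3}\|h\|_\infty^{1/3}\|h\|_1^{2/3}$.

(b) *Let $g,h$ be bounded by $K$ and supported in $B_R$, with $|\hat g-\hat h|\le\varepsilon(1+|\xi|)$ and $\varepsilon\le1$. Then $\|\Gamma(g,g)-\Gamma(h,h)\|_\infty\le C_{K,R}\,\varepsilon^{1/5}$. In particular $\Gamma(g,g)$ is Hölder continuous, with norm at most $C_{K,R}$.*

(c) *Let $0<\epsilon\le\frac12$. If $p-v$ and $p_*-v$ are orthogonal with lengths in $[\frac12,1]$, then $\Gamma(1_{B(p,\epsilon)},1_{B(p_*,\epsilon)})(v)\ge c\epsilon^5$. Moreover,*
$$\Gamma(1_{B(w,r)},1_{B(w,r)})\ge cr^4\epsilon^5\quad\text{on }B\big(w,\sqrt2(1-\epsilon)r\big).$$

*Proof.* Fix $v$ and put $Xg(\omega)=\int_0^\infty|g(v+r\omega)|\,r\,dr$.

(a) In polar coordinates,
$$|\Gamma(g,h)(v)|\le\frac1\pi\iint_{S^2\times S^2}Xg(\omega)Xh(\omega')\,\delta(\omega\cdot\omega')\le C\|Xg\|_{3/2}\|Xh\|_{3/2}.$$
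The last step says that integration over great circles maps $L^{3/2}(S^2)$ to $L^3(S^2)$. By a partition of unity and central projection, this is the $L^{3/2}\to L^3$ bound for the planar Radon transform [22].

For every $r_0>0$ we have $Xg\le r_0^2\|g\|_\infty+r_0^{-1}\int|g|r^2dr$. Optimizing gives $(Xg)^{3/2}\le C\|g\|_\infty^{1/2}\int|g|r^2dr$. Now integrate in $\omega$.

(b) The difference equals $\Gamma(g+h,g-h)$ and is supported in $B_{2R}$, where $X(g+h)\le C$. By the Fourier slice theorem, the integral of $g-h$ over a plane normal to $\omega$ is at most $C\int_{\mathbb R}|\hat g-\hat h|(s\omega)\,ds$ in modulus. (Mollify first, and pass to the limit at the end.) By Plancherel, for any $\Lambda\ge1$ the difference is therefore at most
$$C\int|\hat g-\hat h|\,|\xi|^{-2}d\xi\le C\varepsilon\Lambda^2+C\Lambda^{-1/2}.$$
Take $\Lambda=\varepsilon^{-2/5}$. For the last assertion, let $h$ be a translate of $g$.

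(c) If $|\tilde p-p|\le\epsilon/20$, the plane $v+(\tilde p-v)^\perp$ passes within $\epsilon/2$ of $p_*$. This gives the first bound. For the second, reduce to $w=0$, $r=1$ and $v=se_1$ with $s\ge0$. Then use $p,p_*=v+\frac{1-\epsilon}{\sqrt2}(-e_1\pm e_2)$, which have norm at most $1-\epsilon$. ∎

## 3. Filling the vacuum

For $\zeta=(x,v)$ set $\mathcal Sg(t,\zeta)=\int_0^t\Gamma(g,g)(s,\Phi_{s-t}\zeta)\,ds$.

**Lemma 5.** *Let $E\subset\Omega\times B_{R_0}$ have measure at least $m>0$. Put $g_0(t)=1_E\circ\Phi_{-t}$ and $g_{n+1}=g_n+\mathcal Sg_n$. For $\tau\in(0,1]$ and $R>0$ there are $n$ and $c$, depending only on $\Omega,R_0,m,\tau,R$, such that $g_n\ge c$ almost everywhere on $[\tau,2\tau]\times\Omega\times B_R$.*

*Proof.* For $t\le2$, each $g_n$ is bounded and has bounded velocity support, uniformly in $E$.

*Step 1: a ball in $(t,x,v)$.* Discard a thin boundary layer and use a finite covering. After decreasing $m$, we may assume $E\subset B(x_0,r)\times B_{R_0}$, where $r\ge c$ and $B(x_0,2r)$ is a Euclidean ball in $\Omega$. Let $t_1=\min(\tau/8,r/16R_0)$. All trajectories in this step have speed at most $2R_0$ and stay in $B(x_0,2r)$ until time $4t_1$, so they are straight.

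We use the following remark twice. If $0\le g\le C$ is supported in a fixed ball and $\int g\ge c$, then $\int\Gamma(g,g)=\iint|v-v_*|gg_*\ge c$, and hence $\sup\Gamma(g,g)\ge c$.

We have $\int g_0\,dv\ge c$ on a subset of $[0,t_1]\times\Omega$ of measure at least $c$. At each of its points, Lemma 4(b) gives $\Gamma(g_0,g_0)\ge c$ on a velocity ball of radius $c$. By pigeonholing, one smaller ball works on a Borel subset $\Sigma$ with $|\Sigma|\ge c$. Let $\chi$ be a smooth bump function in that ball. For $t\in[2t_1,3t_1]$ we get $g_1\ge ch$, where
$$h(t,x,v)=\chi(v)\int1_\Sigma\big(s,x-(t-s)v\big)\,ds .$$
The Fourier transform of $h$ in $v$ is
$$\hat h(t,x,\xi)=\int_\Sigma(t-s)^{-3}\chi\Big(\frac{x-y}{t-s}\Big)e^{-i\xi\cdot\frac{x-y}{t-s}}\,dy\,ds ,$$
which is Lipschitz in $(t,x)$ with constant $C(1+|\xi|)$. By Lemma 4(b), $\Gamma(h,h)$ is uniformly Hölder in all variables.

Since $\iint h\,dx\,dv=|\Sigma|\int\chi\ge c$, the remark shows that $\Gamma(h,h)\ge c$ at some point. Hence $g_2\ge c$ on a ball of radius $c$ in $(0,\tau/2)\times\Omega\times\mathbb R^3$.

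*Step 2: the interior.* That ball contains one of finitely many balls chosen in advance. Since $\mathcal S$ is monotone and quadratic, we may restart the iteration from the indicator of such a ball. Nothing now depends on $E$.

Let $U$ be the open set of points $(t,x,v)$, $x\in\Omega$, near which some $g_n$ has a positive lower bound. Suppose $\{(t,x)\}\times\bar B(w,r)\subset U$. By Lemma 4(c), some $\Gamma(g_n,g_n)$ has a positive lower bound near $\{(t,x)\}\times\bar B(w,\frac54r)$. For $v$ in this larger ball, it follows that $(t+s,x+sv,v)\in U$ for every $s\ge0$ with $[x,x+sv]\subset\Omega$.

Taking $s=0$ repeatedly gives all velocities at $(t,x)$. Following polygonal paths at high speed then gives $U\supset[\tau/2,2\tau]\times\Omega\times\mathbb R^3$. So on each compact subset of this product some $g_n$ has a positive lower bound. This finishes the proof on the torus.

*Step 3: the boundary.* There is $s_0\in(0,\tau/8]$ with the following property. For each $x\in\Omega$ there are orthogonal unit vectors $p,p_*$ such that
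$$x-su\in\Omega,\quad\operatorname{dist}(x-su,\partial\Omega)\ge s/4\qquad\text{for }0\le s\le s_0,\ \ u\in B(p,\tfrac1{10})\cup B(p_*,\tfrac1{10}).$$
Near the boundary, take both vectors at $45^\circ$ to the outer normal.

By Step 2 and Lemma 4(c), some $\Gamma(g_n,g_n)$ is at least $c$ on $[\frac58\tau,2\tau]\times\{\operatorname{dist}(\cdot,\partial\Omega)\ge s_0/8\}\times B_2$. Hence, for $t\in[\frac34\tau,2\tau]$ and throughout $\Omega$, we have $g_{n+1}(t,x,\cdot)\ge c$ on the two balls above. The first part of Lemma 4(c), applied to $p+v$ and $p_*+v$, gives
$$\Gamma(g_{n+1},g_{n+1})\ge c\quad\text{on }[\tfrac34\tau,2\tau]\times\Omega\times B_{1/20}.$$
The flow preserves $\Omega\times B_r$ for every $r$. So $g_{n+2}\ge c$ on $\Omega\times B_{1/20}$ from a slightly later time on. Finitely many further uses of Lemma 4(c) reach $B_R$ by time $\tau$. ∎

**Proof of Theorem 3.** At every time, the mass, energy and entropy bounds give a set $E\subset\Omega\times B_{R_0}$ with $|E|\ge m$ on which $f\ge c$. Indeed, little mass lies where $|v|$ is large, where $f$ is large, or where $|v|\le R_0$ and $f$ is small.

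Move the time origin to $t-2\tau$. Put $\Lambda(t,\zeta)=\int_0^tLf(s,\Phi_{s-t}\zeta)\,ds$. Duhamel's formula gives
$$f(t,\zeta)\ge e^{-\Lambda(t,\zeta)}\Big[f(0,\Phi_{-t}\zeta)+\int_0^tQ^+(f,f)(s,\Phi_{s-t}\zeta)\,ds\Big].\tag{3.1}$$
By the mass and energy bounds, $\Lambda$ is bounded in $L^1([0,2\tau]\times\Omega\times B_r)$ for each $r$.

We claim that for all $n$ and $\delta'>0$ there is $K$ with $\|(g_n-Kf)_+\|_{L^1}\le\delta'$ on $[0,2\tau]$. For $n=0$ this follows from (3.1) and Markov's inequality for $\Lambda$.

Assume the claim for $n$, and let $\tilde g=\min(g_n,Kf)$. Then $\|\mathcal Sg_n-\mathcal S\tilde g\|_{L^1}\le C_n\delta'$. Also $\mathcal S\tilde g\le C_nK^2e^\Lambda f$, by (2.1) and (3.1). Discarding the small set where $\Lambda$ is large gives the claim for $n+1$. Lemma 5 now proves the theorem. ∎

**Proof of Theorem 1(1).** Under (A), $\Lambda$ is bounded on bounded velocity sets, so the same induction gives $f\ge c_ng_n$. The time origin is arbitrary. Hence, for $\tau\le1$, we have $f\ge a_0>0$ on $[\tau/2,\infty)\times\Omega\times B_1$.

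Let $r_0=1$ and $r_{n+1}=\sqrt2(1-2^{-n-2})r_n$, so that $r_n\asymp2^{n/2}$. Suppose $f\ge a_n$ on $\Omega\times B_{r_n}$ for $t\ge(1-2^{-n-1})\tau$. Apply (3.1) over a time $2^{-n-2}\tau$, during which $\Lambda\le C$ on $B_{r_{n+1}}$. By (2.1) and Lemma 4(c), the next bound holds with $a_{n+1}=c2^{-6n}a_n^2$. Thus $a_n\ge e^{-C2^n}$, which gives the Gaussian lower bound. ∎

In §§4–7 we assume (A). We fix $\mu=c_0e^{-C_0|v|^2}\le1$ with $f\ge\mu$ for $t\ge1$. In particular $Lf\ge c\langle v\rangle^\gamma$ for $t\ge1$.

## 4. Large velocities

**Lemma 6.** *The quantities $\iint f\psi$, $\psi\in\mathcal I$, are conserved. All moments $\iint f\langle v\rangle^k$ are locally bounded on $(0,\infty)$.*

*Proof.* By (A) and the energy bound, the gain and loss terms are integrable with weight $\langle v\rangle$. This gives conservation of $\iint f\,b\cdot v$. With $z=\langle v\rangle^2$, it also gives, for bounded $\psi$,
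$$\frac d{dt}\iint f\psi(z)=\frac12\int\mathcal Bff_*\,\Delta\psi .\tag{4.1}$$

For $0<s\le1$ take $\psi_n=\min(z,n)^s$. Subadditivity gives $\Delta\psi_n\ge-\min(z,z_*)$. The function $\mathcal Bff_*\min(z,z_*)$ is integrable, by (A) and the energy bound, so Fatou's lemma applies. For $s=1$ it shows that the energy is at least its initial value, so it is conserved. For $s<1$ it shows that $\mathcal Bff_*|\Delta z^s|$ is integrable on bounded time intervals.

For $s>1$, let $\psi_n=z^s$ for $z\le n$, continued along its tangent line. This is affine plus bounded, so (4.1) holds by the conservation laws. For $z_*\le z$, convexity gives
$$\Delta\psi_n\le\psi_n(z+z_*)-\psi_n(z)\le C_s\,z_*\psi_n(z)/z,$$
and hence $\mathcal B\Delta\psi_n\le C_s\langle v_*\rangle^\gamma\psi_n(z)$. By (A) and Gronwall's lemma, if $\iint fz^s$ is finite at some time, it is locally bounded afterwards. Fatou's lemma then makes $\mathcal Bff_*|\Delta z^s|$ integrable on bounded intervals after that time.

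For $|v_*|\le1$ and $|v|\to\infty$, the quantity $z^{-s}\Delta z^s$ tends uniformly to $\cos^{2s}\frac\vartheta2+\sin^{2s}\frac\vartheta2-1$. This is not identically zero when $s\ne1$. By Theorem 1(1), the integrability above therefore makes $\iint f\langle v\rangle^{2s+\gamma}$ finite at almost every positive time concerned. Start with $s=1-\gamma/4$ and iterate. ∎

Consequently $\mathcal H(t)+\int_0^tD\le\mathcal H(0)$. We may assume $\mathcal H(0)>0$. Define
$$h=f-M,\qquad\theta=\min(h/M,1),\qquad q=h\theta,\qquad y=M\int_0^{h/M}\min(s,1)\,ds .$$
Then $\mathcal Ty=\theta\,Q(f,f)$. We have $|\theta|\le1$, $q/2\le y\le q$ and $q\asymp(\sqrt f-\sqrt M)^2$, as well as
$$|h|\le q+M|\theta|,\qquad M\theta^2\le q\le f+M\le3M+q.\tag{4.2}$$
Put $P(t)=\iint q$, so that $P\le C\mathcal H$.

**Lemma 7.** *For some $k\ge4$, the function $Y(t)=\iint y\langle v\rangle^k$ satisfies*
$$Y'\le-cY+CP\quad(t\ge1),\qquad Y(t)\le C\mathcal H(0)\quad(t\ge2).$$
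*In particular $\iint f\langle v\rangle^4\le C$ for $t\ge2$.*

*Proof.* Work at fixed $(t,x)$. Put $w=\langle v\rangle^k$ and $[q]_j=\int q\langle v\rangle^jdv$. By (A), $[q]_\gamma\le C$. Until $k$ is fixed, constants without a subscript are independent of $k$. We have
$$Q(f,f)=Q^+(h,f+M)-h\,Lf-M\,Lh.\tag{4.3}$$
Multiply by $\theta w$ and integrate in $v$. The middle term contributes at most $-c[q]_{k+\gamma}$.

By (4.2) and Cauchy–Schwarz, $[|h|]_\gamma\le C[q]_\gamma^{1/2}$ and $[M|\theta|]_{k+\gamma}\le C_k[q]_0^{1/2}$. So the last term contributes at most $C_k[q]_k$.

For the gain term, note that $z'\le\frac12(1+|e\cdot\sigma|)(z+z_*)$, where $e$ is the direction of $v+v_*$. Therefore
$$\int\mathcal Bw'd\sigma\le\frac Ck(z+z_*)^{\frac{k+\gamma}2}\le\frac Ck\big(\langle v\rangle^{k+\gamma}+\langle v_*\rangle^{k+\gamma}\big)+C_k\big(\langle v\rangle^k\langle v_*\rangle^\gamma+\langle v\rangle^\gamma\langle v_*\rangle^k\big).$$
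For the second inequality, distinguish whether or not $\min(z,z_*)\le\max(z,z_*)/k$. It follows that
$$\int\mathcal B\,(qq_*+qM_*+Mq_*)\,w'\le\frac Ck[q]_{k+\gamma}+C_k[q]_k.\tag{4.4}$$

By (4.2), the gain contribution is at most three times the left side of (4.4), plus $3\int\mathcal BMM_*|\theta||\theta'|w'$. Use $2|\theta||\theta'|\le k^{1/2}\theta^2+k^{-1/2}\theta'^2$. The $\theta^2$ part is controlled by (4.4), since $M\theta^2\le q$. For the other part,
$$\int\mathcal BMM_*\theta'^2w'=\int M\theta^2w\,LM\le C[q]_{k+\gamma}.$$
So the gain contributes at most $Ck^{-1/2}[q]_{k+\gamma}+C_k[q]_k$.

Fix $k$ large, interpolate $[q]_k$ between $[q]_0$ and $[q]_{k+\gamma}$, and integrate in $x$. Lemma 6 justifies the computation, and we obtain
$$Y'\le-c\iint q\langle v\rangle^{k+\gamma}+CP .$$
This proves the first claim. By Hölder's inequality and $P\le C\mathcal H(0)$, the ratio $Z=Y/\mathcal H(0)$ satisfies $Z'\le-cZ^{1+\gamma/k}+C$ for $t\ge1$. Hence $Z\le C$ for $t\ge2$. ∎

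## 5. What the entropy production controls

We use the coercivity of the linearized operator [2]. Let $m$ be a Maxwellian, and let $\Pi_m$ be the orthogonal projection of $L^2(m)$ onto $\operatorname{span}(1,v,|v|^2)$. For $\varphi\in L^2(\langle v\rangle^\gamma m)$,
$$\int\mathcal B\,mm_*(\Delta\varphi)^2\ge c\int(\varphi-\Pi_m\varphi)^2\langle v\rangle^\gamma m\,dv.\tag{5.1}$$
By scaling and translation, $c$ is uniform over compact families of Maxwellians. Put $\nu=\mu^2$ and $\Pi=\Pi_\nu$.

**Lemma 8.** *Let $f=f(v)$ satisfy $f\ge\mu$ and $\int f\langle v\rangle^\gamma\le A$. Write $g=\log f$ and $d=d(f)$. There are constants $K\ge3$ and $\varepsilon_0,c,C$ such that:*

(a) $\|Q(f,f)\|_1^2+\|g-\Pi g\|^2_{L^2(\nu)}\le Cd$, *and* $\|g\|_{L^2(\nu)}\le C$.

(b) $\int_{\{f>K\}}\langle v\rangle^\gamma f\log f\le Cd$.

(c) *Let $\phi\in\operatorname{span}(1,v,|v|^2)$, and suppose $\mathcal E:=d+\|g-\phi\|_{L^2(\nu)}^2\le\varepsilon_0$. Then the coefficient of $|v|^2$ in $\phi$ is at most $-c$, and $\|\sqrt f-e^{\phi/2}\|_2^2\le C\mathcal E$.*

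*Proof.* (a) The quantity $(r-s)\log(r/s)$ dominates both $4(\sqrt r-\sqrt s)^2$ and $\min(r,s)\log^2(r/s)$. The first bound gives
$$\int\mathcal B\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2\le d.\tag{5.2}$$
Since $\int\mathcal Bff_*\le C$, Cauchy–Schwarz gives $\|Q(f,f)\|_1^2\le Cd$.

Both $ff_*$ and $f'f'_*$ are at least $\nu\nu_*$. So the second bound gives $\int\mathcal B\nu\nu_*(\Delta g)^2\le4d$, and (5.1) applies. Finally, $g^2\le C(\langle v\rangle^4+f)$.

(b) Fix $v\neq0$ with $F=f(v)>K$. Let $v_*$ range over the unit ball centred at $-2v/|v|$. There $f_*\ge c$ and $\mathcal B\ge c\langle v\rangle^\gamma$. The set $E=\{f>F^{1/4}\}$ has measure at most $AK^{-1/4}$.

For fixed $\sigma$, the map $v_*\mapsto v'$ has Jacobian $(1-\cos\vartheta)/8$ and is injective where this is nonzero. So the pairs $(v_*,\sigma)$ with $v'\in E$ have measure at most $C(\epsilon+|E|/\epsilon)$ for every $\epsilon>0$. The same holds for $v'_*$.

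For large $K$, at least half of all pairs therefore satisfy $f'f'_*\le F^{1/2}$, while $ff_*\ge cF$. On these pairs the integrand of $d$ is at least $c\langle v\rangle^\gamma F\log F$. Integrate in $v$.

(c) By (a), the coefficients of $\phi=a+b\cdot v+c_2|v|^2$ are bounded. Put $m=e^\phi$ and $u=\sqrt f-\sqrt m$. Using the mean value theorem on $\{f\le K\}$ and (b) on $\{f>K\}$, we get
$$\int_{B_R}u^2\le C_R\,\mathcal E.\tag{5.3}$$
Thus $\int_{B_R}m\le2A+2C_R\mathcal E$. If $c_2\ge-R^{-2}$, the half ball $\{b\cdot v\ge0\}$ gives $\int_{B_R}m\ge cR^3$. Choosing $R$ large and then $\varepsilon_0$ small, we conclude that $c_2<-R^{-2}$. So $m$ lies in a compact family of Maxwellians.

For every $R$ we now have $\|u\|_2^2\le C_R\mathcal E+CR^{-\gamma}$. Hence $\|u\|_2$ is as small as we like if $\varepsilon_0$ is small.

Let $\|u\|_*^2=\int u^2\langle v\rangle^\gamma$, which is finite. Put $u^\perp=u-\sqrt m\,\Pi_m(u/\sqrt m)$. We have
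$$\sqrt{f'f'_*}-\sqrt{ff_*}=\sqrt{mm_*}\,\Delta(u/\sqrt m)+u'u'_*-uu_* .$$
So (5.1) and (5.2) give $\|u^\perp\|_*^2\le Cd+C\|u\|_2^2\|u\|_*^2$. By equivalence of norms in finite dimension, $\|u-u^\perp\|_*\le C\|u-u^\perp\|_{L^2(B_1)}$. With (5.3), these give
$$\|u\|_*^2\le C\mathcal E+C\|u\|_2^2\|u\|_*^2 .$$
The last term is absorbed. ∎

**Corollary 9.** *For $t\ge1$ we have $\mathcal H\le C(Y+D)$ and $\mathcal H'=-D$.*

*Proof.* Where $f\le2M$, the entropy density is at most $Cq$. Elsewhere $f\le2q$, so it is at most $Cq\langle v\rangle^2+1_{f>K}f\log f$. Lemma 8(b) gives the first claim.

Next, $|\log f|\le C\langle v\rangle^2+1_{f>K}\log f$. By Lemmas 6 and 8(b), both $fLf\,|\log f|$ and $Q^+\langle v\rangle^2$ are integrable on bounded time intervals. So is the nonnegative function
$$Q^+\log^+f=fLf\log^+f+\mathcal T\int_0^f\log^+s\,ds,$$
because $\iint f\log^+f$ is bounded. This justifies the usual symmetrization proof of the H-theorem. ∎

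## 6. Rigidity

Let $I$ be an open time interval of length one. In this section $\|\cdot\|$ is the norm of $L^2(I\times\Omega\times\mathbb R^3,\nu\,dv\,dx\,dt)$.

**Lemma 10.** *Suppose $\|g\|<\infty$ and $\mathcal Tg=S$. Put*
$$\delta=\|g-\Pi g\|+\Big\|\int|S|\sqrt\nu\,dv\Big\|_{L^2(I\times\Omega)} .$$
*Then there is $\phi\in\mathcal I$ with $\|g-\phi\|\le C\delta$, where $C=C(\Omega,\nu)$.*

*Proof.* Call $\psi=\alpha(t,x)p(v)$ a test function in either of two cases:

- $p$ is a polynomial and $\alpha\in C_c^\infty(I\times\Omega)$;
- $p=1$ and $\alpha\in C_c^\infty(I\times\bar\Omega)$.

Test functions are continuous along trajectories, so $\int(g\,\mathcal T\psi+S\psi)\nu=0$. Hence
$$\Big|\int\Pi g\;\mathcal T\psi\;\nu\Big|\le C_p\,\delta\,\|\alpha\|_{H^1}.\tag{6.1}$$

Write $\Pi g=a+b\cdot v+c|v|^2$. Let $\mathcal O=I\times\Omega$, or $\mathcal O=I\times(0,1)^3$ on the torus. By (6.1), the coefficients of the cubic polynomial $\mathcal T\Pi g$ are $O(\delta)$ in $H^{-1}(\mathcal O)$. These are
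$$\partial_ta,\qquad\partial_tb_i+\partial_ia,\qquad2\delta_{ij}\partial_tc+\partial_ib_j+\partial_jb_i,\qquad\partial_ic.\tag{6.2}$$

Every third derivative of $(a,b,c)$ in $(t,x)$ is a linear combination of second derivatives of the expressions (6.2). Indeed, the first two expressions give $\partial_t^2b$. The last two give $\nabla(\partial_ib_j+\partial_jb_i)$, and hence $\nabla^2b$. This accounts for all third derivatives of $b$. The second expression then gives $\nabla^3a$, and the third gives $\partial_t^3c$. All remaining third derivatives contain $\partial_ta$ or $\nabla c$.

On a bounded connected Lipschitz domain, Nečas' inequality [21] states that
$$\inf_{\kappa\in\mathbb R}\|u-\kappa\|_{H^{-j}}\le C\|\nabla u\|_{H^{-j-1}}\qquad(j=0,1,2).$$
Applying it three times on $\mathcal O$ shows that $a,b,c$ are within $C\delta$, in $L^2(\mathcal O)$, of polynomials of degree at most two in $(t,x)$. Thus $\|g-\tilde g\|\le C\delta$ for some $\tilde g\in\mathcal V$, where $\mathcal V$ is the finite-dimensional space of functions $a+b\cdot v+c|v|^2$ with such coefficients.

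Let $\mathcal V_0$ be the common kernel in $\mathcal V$ of the forms $\varphi\mapsto\int\varphi\,\mathcal T\psi\,\nu$. Finitely many test functions define it, so (6.1) gives $\operatorname{dist}(\tilde g,\mathcal V_0)\le C\delta$. It remains to show that $\mathcal V_0\subset\mathcal I$. For an element of $\mathcal V_0$, all expressions (6.2) vanish.

*On the torus* they vanish as distributions on $I\times\mathbb T^3$. The periodic extensions of $a,b,c$ have vanishing third derivatives, so they do not depend on $x$. By (6.2) they do not depend on $t$ either.

*In a domain,* the test functions with $p=1$ give $b\cdot n=0$ on $\partial\Omega$. We have $c=c(t)$ and $3c'=-\operatorname{div}b$. Integrating over $\Omega$ gives $c'=0$, so $b(t,\cdot)$ is a rigid field. Since $\partial_tb$ is divergence free and tangent to the boundary,
$$\int_\Omega|\partial_tb|^2=-\int_\Omega\partial_tb\cdot\nabla a=0 .$$
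Hence $b$ is independent of $t$ and $a$ is constant. ∎

## 7. Proof of Theorem 1(2)

We first show that
$$\int_IP\le C\int_ID\qquad\text{for }I=(t,t+1),\ t\ge2.\tag{7.1}$$
Since $P$ is bounded, we may assume that $\delta^2:=\int_ID$ is small.

The function $g=\log f$ satisfies $\mathcal Tg=Q(f,f)/f$, and $\sqrt\nu/f\le1$. By Lemmas 8(a) and 10 there is $\phi\in\mathcal I$, with bounded coefficients, such that
$$\int_I\int_\Omega\mathcal E\le C\delta^2,\qquad\mathcal E(t,x)=d(f)+\|g-\phi\|^2_{L^2(\nu\,dv)} .$$
As $\delta$ is small, $\mathcal E\le\varepsilon_0$ on a set of positive measure. The coefficient of $|v|^2$ in $\phi$ is constant, so Lemma 8(c) places $\tilde M=e^\phi$ in a compact family of equilibria.

The bound $\int(\sqrt f-\sqrt{\tilde M})^2dv\le C\mathcal E$ holds by Lemma 8(c) where $\mathcal E\le\varepsilon_0$. It holds elsewhere because its left side is bounded. Therefore
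$$\int_I\big\|\sqrt f-\sqrt{\tilde M}\big\|^2_{L^2_{x,v}}\le C\delta^2.\tag{7.2}$$

Let $\psi=\log(M/\tilde M)\in\mathcal I$, and let $|\psi|$ be a fixed norm of it. By Lemma 6 and the fourth moment bound of Lemma 7, at each time in $I$,
$$J:=\iint(M-\tilde M)\psi=\iint(f-\tilde M)\psi\le C|\psi|\,\big\|\sqrt f-\sqrt{\tilde M}\big\|_{L^2_{x,v}} .$$
Also $J\ge c|\psi|^2$ and $J\ge4\|\sqrt M-\sqrt{\tilde M}\|_2^2$. Hence $\|\sqrt M-\sqrt{\tilde M}\|_2\le C\|\sqrt f-\sqrt{\tilde M}\|_2$, and (7.2) gives (7.1).

Summing (7.1) and using Corollary 9, we get $\int_t^\infty(P+D)\le C\mathcal H(t)$ for $t\ge2$. Lemma 7 then gives $\int_t^\infty Y\le C(Y+\mathcal H)(t)$. Since $\mathcal H\le C(Y+D)$,
$$\mathcal W(t):=\int_t^\infty(\mathcal H+Y)\le C(\mathcal H+Y)(t)=-C\mathcal W'(t).$$
Lemma 7 also gives $\mathcal W(2)\le C\mathcal H(0)$. Thus
$$\mathcal H(t+1)\le\mathcal W(t)\le Ce^{-\lambda t}\mathcal H(0)\qquad(t\ge2).$$
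For earlier times use $\mathcal H(t)\le\mathcal H(0)$. ∎

By Lemma 6 and Corollary 9, the solution may be restarted at any $t\ge1$. This gives $\mathcal H(t+T_0)\le\frac12\mathcal H(t)$ for a fixed $T_0$, which is the integrated Cercignani inequality of §1.3.

## 8. Proof of Theorem 2

Now $Q^+=\Gamma$ and $\Omega=\mathbb T^3$, and (A) is not assumed. Write
$$j=\int f|v|\,dv,\qquad\rho_W=\int_{|v|\ge W}f\,dv .$$
Then $Lf\le A|v|+j$ and $\int\rho_W\,dx\le CW^{-2}$. Fix $T'<T$ and put
$$N=N(T'),\qquad G=N\langle v\rangle^{-k},\qquad F=N\langle v\rangle^{3-k}.$$
All estimates in Steps 1–5 concern times at most $T'$, and no constant depends on $N$ or $T'$.

### Step 1: a barrier estimate

Let $\eta>0$ be small. For $|v|\ge1/\eta$, split $f(p)=f_s+f_h$ according as $|p|<\eta|v|$ or not. For $|v|<1/\eta$, put $f_s=0$ and $f_h=f$. In both cases
$$\Gamma(f,f)\le2\Gamma(f_s,f)+\Gamma(f_h,f_h).$$

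If $|p|<\eta|v|$, the plane $v+(p-v)^\perp$ lies at distance at least $(1-\eta^2)^{1/2}|v|$ from the origin. So the integral of $f$ over it is at most $\frac{2\pi}{k-2}(1+C\eta)\langle v\rangle^2G$. For $|v|\ge1/\eta$ we also have $\langle v\rangle^2/|p-v|\le(1+C\eta)|p-v|$. Therefore
$$2\Gamma(f_s,f)\le\frac4{k-2}(1+C\eta)\,G\,Lf .$$
Since $k>6$, we can fix $\eta$ so that the prefactor is a number $\kappa<1$.

Let $\rho_h=\int f_h$. We have $\|f_h\|_\infty\le CG(v)$ and $\rho_h\le C\min(1,F)$. Lemma 4(a) gives
$$\Gamma(f,f)\le\kappa\,G\,Lf+C\,G\langle v\rangle F^{-1/3}\rho_h^{4/3},\qquad F^{-1/3}\rho_h^{4/3}\le C\min(\rho_h,F^{-1/3}).\tag{8.1}$$

The last term of the first inequality is at most $CNG$. Duhamel's formula therefore gives
$$N(T')\le\max\big(N(t),\kappa N(T')\big)+C(T'-t)N(T')^2\qquad(t<T').$$
When $T'-t$ is small, the maximum must be $N(t)$. So $N(\cdot)$ is locally Lipschitz, with $N'\le CN^2$. Hence $N(t)\le2N(0)$ for $t\le2\tau$, where $\tau\in(0,1]$ depends only on the allowed quantities.

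We may now assume that $T'>2\tau$ and that $N$ is large.

### Step 2: a flux estimate

Let $0<r\le\frac12$, $U>0$, $x_0\in\mathbb T^3$, and let $J$ be a time interval. We claim that
$$\int_J\int_{B(x_0,r)}\int_{|v|>U}f|v|\le Cr\big(U^{-2}+|J|\,U^{-1}\big).\tag{8.2}$$

Let $\alpha$ be the odd $1$-periodic function with $\alpha'=\frac1{2r}1_{[-r,r]}-1$ on $[-\frac12,\frac12]$. Set
$$\psi=1_{|v|>U}\sum_i\alpha(x_i-x_{0,i})\frac{v_i}{|v|} .$$
Then $|\psi|\le C1_{|v|>U}$ and
$$\mathcal T\psi\ge\Big(\frac1{2r}1_{B(x_0,r)}-1\Big)|v|\,1_{|v|>U}.$$
The energy bound gives $|\iint f\psi|\le CU^{-2}$ and $\iint_{|v|>U}f|v|\le C/U$.

Any collision involving a speed above $U$ has an incoming speed above $U/2$. The density bound therefore gives
$$\iint_{|v|>U}|Q(f,f)|\le CA\iint_{|v|>U/2}f|v|\le C/U .$$
Integrating $\mathcal T(f\psi)$ over $J$ proves (8.2).

### Step 3: the collision frequency loses only a small power

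Put $\epsilon=1/(200k)$. We claim that on $[2\tau,T']$,
$$Lf\ge\ell\,\langle v\rangle,\qquad\text{where }\ell=cN^{-\epsilon}\le1.\tag{8.3}$$

Fix $(t,x)$. Let $R\ge1$ and $s_0=\min(\tau,1/2R)$. For $s\le s_0$, apply (8.2) with $r=Rs$ and $J=[t-s,t-s/2]$. Speeds below $U$ contribute at most $AU$ to $j$. We obtain
$$\frac1{|B_R|}\int_{B_R}\int_{s/2}^sj(t-s',x-s'u)\,ds'\,du\le C\Big[Us+\frac1{R^2}\Big(\frac1{(Us)^2}+\frac1{Us}\Big)\Big].$$
With $Us=R^{-2/3}$, the right side is at most $CR^{-2/3}$, where $C$ is independent of $R$.

Sum over the dyadic scales between $1/N$ and $s_0$, and use $j\le CN$ on smaller scales. This gives
$$\frac1{|B_R|}\int_{B_R}\int_0^{s_0}Lf(t-s,x-su,u)\,ds\,du\le C+CR^{-2/3}\log N .$$
Fix $R$ so that $4CR^{-2/3}\le\epsilon$. By Markov's inequality, for at least three quarters of the $u\in B_R$,
$$\exp\Big(-\int_0^{s_0}Lf(t-s,x-su,u)\,ds\Big)\ge cN^{-\epsilon}.\tag{8.4}$$

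Next apply Theorem 3 with a small $\delta$, and call its constant $c_1$. Outside a set of points of $[t-\tau,t]\times\mathbb T^3$ of measure at most $\sqrt\delta$, the velocity set $E=B_R\cap\{f<c_1\}$ has measure at most $\sqrt\delta$. At these good points, Lemma 4(a) and (c) give, for small $\delta$,
$$\Gamma(f,f)\ge c_1^2\big[\Gamma(1_{B_R},1_{B_R})-2\Gamma(1_E,1_{B_R})\big]\ge c\quad\text{on }B_R .$$

The map $(s,u)\mapsto(t-s,x-su)$ is injective on $[s_0/2,s_0]\times B_R$, with Jacobian $s^3\ge c$. Hence, for small $\delta$, at least three quarters of the $u\in B_R$ meet good points for at least half of these $s$.

Together with (8.4), Duhamel's formula gives $f(t,x,u)\ge cN^{-\epsilon}$ on half of $B_R$, for almost every $(t,x)$. This implies (8.3).

Lemma 4(a) also gives $\Gamma(f,f)\le C\|f\|_\infty^{2/3}$, with the supremum taken over $[0,T']$. By (8.3), $\|f\|_\infty\le C+C\ell^{-1}\|f\|_\infty^{2/3}$. Thus
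$$\|f\|_\infty\le C\ell^{-3}.\tag{8.5}$$

### Step 4: fast particles disperse

For $W\ge1$ put $F_W=NW^{3-k}$. We claim that on $[2\tau,T']$,
$$\rho_W\le C\ell^{-2}(1+F_W)^2\,W^{-1/6}.\tag{8.6}$$
By dyadic summation, it suffices to bound the mass in the shell $W\le|v|\le2W$. In this shell,
$$f(t,x,v)\le CW^{-k}+\int_0^{t-2\tau}e^{-\ell Ws}\,\Gamma(f,f)(t-s,x-sv,v)\,ds .$$
The first term contributes at most $CW^{3-k}$.

*Times $s\le W^{-7/6}$.* Since $j\le AW+CNW^{4-k}$, we have $Lf\le CW(1+F_W)$. So (8.1) gives $\Gamma(f,f)\le C(1+F_W)^2W^{-2}$. These times contribute at most $C(1+F_W)^2W^{-1/6}$.

*Times $s\ge W^{-7/6}$.* One of the incoming speeds is at least $W/2$. By Lemma 4(a) and (8.5),
$$\Gamma(f,f)\le2\Gamma\big(f,f1_{|p|\ge W/2}\big)\le C\ell^{-1}F_W^{1/3}W^{-1}\rho_{W/2}^{2/3}.$$
The average of $\rho_{W/2}(t-s,x-sv)$ over $|v|\le2W$ is at most $C(1+(Ws)^{-3})W^{-2}$. By Jensen's inequality, these times contribute at most
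$$C\ell^{-1}F_W^{1/3}W^{2/3}\int_{W^{-7/6}}^\infty e^{-\ell Ws}\big(1+(Ws)^{-2}\big)ds\le C\ell^{-1}F_W^{1/3}W^{-1/3}\big(\ell^{-1}+W^{1/6}\big).$$
This proves (8.6).

### Step 5: closing the estimate

If $F\ge N^{1/(14k)}$, then $F^{-1/3}\le N^{-1/(42k)}$.

Otherwise $\langle v\rangle\ge N^{1/k}$. Since $N$ is large, (8.6) applies with $W=\eta|v|$ and gives
$$\rho_h\le C\ell^{-2}N^{\frac1{7k}-\frac1{6k}}=C\ell^{-2}N^{-1/(42k)} .$$

In both cases, (8.1) and (8.3) give
$$\Gamma(f,f)\le\big(\kappa+CN^{3\epsilon-1/(42k)}\big)\,G\,Lf\quad\text{on }[2\tau,T'].$$
The exponent is negative. If $N$ exceeds a fixed constant, the bracket is at most $\kappa'=(1+\kappa)/2<1$. Duhamel's formula then gives $N\le\max(2N(0),\kappa'N)$, so $N\le2N(0)$. Thus $N\le C$, independently of $T'$.

### Step 6: uniform convergence

Let $T=\infty$. Condition (A) now holds. By Theorem 1 and the Csiszár–Kullback inequality, $h=f-M$ satisfies $\|h(t)\|_{L^1}\le Ce^{-ct}$. Also $Lf\ge c$ for $t\ge1$.

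Put $n=\int|h|\,dv\le C$. Lemma 4(a) gives $|\Gamma(h,f+M)|\le Cn^{2/3}$, and Cauchy–Schwarz gives $|M\,Lh|\le Cn^{1/2}$. So (4.3) yields
$$|h(t,x,v)|\le Ce^{-ct}+C\int_0^te^{-cs}\,n^{1/4}(t-s,x-sv)\,ds.\tag{8.7}$$
Integrate over $|v|\le R$, with $R\ge1$, and use Jensen's inequality as in Step 4:
$$n(t,x)\le CR^{3-k}+CR^3\Big[e^{-ct}+\int_0^te^{-cs}(1+s^{-3/4})\|h(t-s)\|_{L^1}^{1/4}\,ds\Big]\le CR^{3-k}+CR^3e^{-c't}.$$
Taking $R=e^{c't/k}$ shows that $\|n(t)\|_\infty$ decays exponentially. By (8.7), so does $\|h(t)\|_\infty$. Interpolation with $|h|\le C\langle v\rangle^{-k}$ completes the proof. ∎
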